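\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\priv}{\setminus}
\newcommand{\into}{\rightsquigarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\cat}{cat}
\newcommand{\prf}{\noindent{\it Proof:} }
\newcommand{\cqfd}{\hfill$\square$\medskip}

\begin{document}
\title{Symplectic barriers and minimal Darboux atlases}
\author{Claude}
\date{Autonomous unpublished manuscript}

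\begin{abstract}
Rudyak and Schlenk asked whether the number of Darboux balls needed to cover a closed symplectic manifold is determined by the evident constraints coming from volume and smooth topology. Using barriers of codimension two, we prove that it is for all simply connected manifolds and for all four-manifolds.
\end{abstract}

\maketitle

\section{Introduction}
A closed symplectic manifold can be compared with the standard ball by packing it with disjoint balls, or by covering it with overlapping ones. The second problem was studied by Rudyak and Schlenk \cite{RS}. Let $(M,\om)$ be closed and connected, of dimension $2n$. A {\it Darboux ball} is the image of a symplectic embedding of a round open ball of $\R^{2n}$, and $S_B(M)$ is the least number of Darboux balls that cover $M$. It has two evident lower bounds. The first is the least number $b(M)$ of smoothly embedded balls that cover $M$, which is at least $n+1$ because $[\om]^n\neq0$. The second comes from the volume: if $w$ is the Gromov width of $M$, one needs at least
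$$
\gamma(M):=\big\lfloor n!\vol(M)/w^n\big\rfloor+1
$$
balls. Put $\lambda(M):=\max\{b(M),\gamma(M)\}$.

\begin{thm*}[\cite{RS}] $\lambda(M)\leq S_B(M)\leq\max\{\lambda(M),2n+1\}$.
\end{thm*}

Rudyak and Schlenk ask whether $S_B(M)=\lambda(M)$ always holds. Their theorem leaves this open in the range $n+1\leq\lambda\leq2n$, already for products of two spheres. To our knowledge it is still the best general estimate; see \cite{MP} for its application to Hermitian symmetric spaces.

We approach this question through barriers. Biran \cite{Bi} found that removing a Lagrangian skeleton can make a closed symplectic manifold very narrow. Related phenomena appear in \cite{SSVZ,HHO,OS}, and Opshtein \cite{Op} carried them over to prequantization bundles. In \cite{Op}, the smallness of the complement of a barrier serves as an obstruction: a large object has to meet the barrier. We use this smallness in a construction. A set from which a barrier has been removed can be swallowed by a ball, and $n+1$ barriers of codimension two in general position have no common point.

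The fundamental group enters through one integer. An open subset of $M$ is {\it $\pi_1$-trivial} if all its loops are contractible in $M$. Following Fox \cite{Fo}, let $d(M)$ be the least $d$ such that $d+1$ open $\pi_1$-trivial sets cover $M$. Thus $d(M)=0$ if $M$ is simply connected, and $d(M)\leq b(M)-1$. If $\pi_1(M)$ is free then $d(M)\leq1$, as one sees by mapping $M$ to a wedge of circles.

\begin{thm}\label{t:main}
Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n\geq4$, let $O\subset M$ be a connected open set, and let $k$ be an integer such that
$$
k\vol(O)>\vol(M)\qquad\text{and}\qquad k\geq n+1+\lfloor d(M)/2\rfloor .
$$
Then there are Hamiltonian diffeomorphisms $\varphi_1,\dots,\varphi_k$ of $M$ such that
$$
M=\varphi_1(O)\cup\dots\cup\varphi_k(O).
$$
\end{thm}

When $M$ is simply connected and $\om$ is exact on $O$, both conditions on $k$ are also necessary. Taking for $O$ a Darboux ball, we get:

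\begin{cor}\label{c:atlas}
If $2n\geq4$, then $S_B(M)\leq\max\{\gamma(M),\,n+1+\lfloor d(M)/2\rfloor\}$. The equality $S_B(M)=\lambda(M)$ holds in each of the following cases.
\begin{itemize}
\item The group $\pi_1(M)$ is trivial or free. Then $S_B(M)=\max\{\gamma(M),n+1\}$.
\item The dimension is $4$. Then $S_B(M)=\max\{\gamma(M),3+\lfloor d(M)/2\rfloor\}$.
\item $\lambda(M)\geq2n$.
\end{itemize}
\end{cor}

The bound $n+1+\lfloor d/2\rfloor$ is a symplectic counterpart of Dranishnikov's estimate of the Lusternik--Schnirelmann category by the average of the dimension and the cohomological dimension of $\pi_1$ \cite{Dr}. We do not settle the question of Rudyak and Schlenk for all fundamental groups in higher dimensions. What remains of it is the following.

\begin{question*}
Does $S_B(M)=\lambda(M)$ hold when $\lambda(M)<n+1+\lfloor d(M)/2\rfloor$?
\end{question*}

We use neither polarizations nor holomorphic curves. The barriers are built by hand, because we need ambient isotopies and make no rationality assumption on $[\om]$.

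\medskip
\noindent{\bf Organization of the paper.} Section \ref{s:ex} gives examples. In section \ref{s:idea} we outline the proof and deduce corollary \ref{c:atlas}. Section \ref{s:tech} collects preliminary lemmas, which are variations on known arguments. The barriers are constructed in sections \ref{s:face} and \ref{s:thin}, and theorem \ref{t:main} is proved in section \ref{s:proof}.

\medskip
\noindent{\bf Notation and convention.}
\begin{itemize}
\item From now on $2n\geq4$. Volumes refer to $\om^n/n!$.
\item A {\it domain} is a compact submanifold of codimension $0$ with smooth, possibly empty, boundary. A {\it graph} is a finite union of smoothly embedded compact arcs that meet only at their endpoints.
\item A {\it pair of balls} $(B,B_0)$ consists of the interior $B$ of a smoothly embedded closed $2n$-ball and a smaller concentric closed ball $B_0$. No symplectic condition is imposed.
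\item A set has {\it codimension $\geq r$} if it lies in a countable union of submanifolds of codimension $\geq r$.
\item A compact set is $\pi_1$-trivial if it has a $\pi_1$-trivial open neighbourhood.
\item $\Ham_c(W)$ is the group generated by Hamiltonians with compact support in the open set $W$. For $\om=\sum dp_i\wedge dq_i$, Hamilton's equations are $\dot q=\partial_pH$, $\dot p=-\partial_qH$.
\end{itemize}

\section{Examples}\label{s:ex}
\noindent{\bf Four-manifolds.} Consider $S^2(a)\times S^2(a')$, with factors of areas $a\geq a'$. By Gromov's non-squeezing theorem its width is $a'$, so
$$
S_B\big(S^2(a)\times S^2(a')\big)=\lfloor2a/a'\rfloor+1 .
$$
The theorem of \cite{RS} gives this value only for $a\geq2a'$. In particular, three Darboux balls cover the monotone $S^2\times S^2$. For a ruled surface over a base of positive genus, $d\leq2$ and the cup-length gives $b\geq4$. Hence $S_B=\max\{\gamma,4\}$.

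\medskip
\noindent{\bf Projective spaces and Grassmannians.} Give area $1$ to the lines of $\C P^n$. Theorem \ref{t:main} shows that $\C P^n$ is covered by $n+1$ balls of capacity $a\leq1$ exactly when $(n+1)a^n>1$. With the same normalization, a complex Grassmannian has width $1$ \cite{KT}. If $n$ is its complex dimension and $\delta$ its Pl\"ucker degree, we get $S_B=\max\{n,\delta\}+1$. For $G_{2,4}$, $G_{2,5}$ and $G_{2,6}$ this is $5$, $7$ and $15$.

\section{Idea of proof}\label{s:idea}
The argument of \cite{RS}, which its authors attribute to Gromov, uses the fact that a ball can swallow any family of small disjoint cubes of smaller total volume. Such a family is the complement of a system of walls of codimension one, and it takes $2n+1$ generic systems of walls to have no common point. This is where the number $2n+1$ comes from.

Suppose that $M$ is simply connected and $k=n+1$. We first place $n$ balls so that they cover most of the volume. The remaining ball swallows what is left, up to a system of walls $X$. The main point is that each of the $n$ other balls can now swallow a neighbourhood of $X$ {\it up to a barrier of codimension two}, without releasing what it already contains. Since $1+2n>2n$, a small perturbation leaves no point uncovered.

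The barrier is produced by cutting $X$ into flat faces and pushing a neighbourhood of each face towards its boundary. We do this with Hamiltonian flows that are singular along a set of codimension two and repel from it. In the end only a graph is left, and graphs are flexible. If $M$ is not simply connected, each ball also needs some walls to cut its non-contractible loops. We arrange that at most $\max\{d,1\}$ balls have walls at any given point, which leads to the condition on $k$.

\medskip
\noindent{\it Proof of corollary \ref{c:atlas}:} If $k\geq\gamma(M)$, there is a Darboux ball $O$ with $k\vol(O)>\vol(M)$, so theorem \ref{t:main} gives the inequality. For the equality it is enough to check that $\lambda\geq n+1+\lfloor d/2\rfloor$. This is clear when $d\leq1$. It also holds when $\lambda\geq2n$, because $d\leq\lambda-1$.

In dimension $4$, let $\cat(M)\leq b(M)$ be the least number of open sets, contractible in $M$, that cover $M$. Then $d+1\leq\cat(M)\leq5$, which settles the cases $d=3$ and $d=4$. If $d=2$, the group $\pi_1(M)$ is not free. By Dranishnikov, Katz and Rudyak \cite{DKR}, a closed manifold of dimension at least $3$ whose fundamental group is not free has $\cat\geq4$. So $b(M)\geq3+\lfloor d/2\rfloor$ in all cases. \cqfd

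\section{Technical preliminaries}\label{s:tech}
\subsection{Moves.}
\begin{definition}
Let $\Omega\subset M$ be open. A map $\Phi:\Omega\to M$ is a {\em move} if it coincides, on each compact subset of $\Omega$, with some Hamiltonian diffeomorphism of $M$.
\end{definition}
A move is a symplectic embedding, and a composition of moves is a move. By a {\it Hamiltonian isotopy of embeddings} we mean a smooth family of embeddings $\Phi_t:\Omega\to M$, starting at the inclusion, whose velocity is the Hamiltonian vector field of a function $H_t$ defined on $\Phi_t(\Omega)$. Cutting off $H_t$ away from the trace of a compact set shows that $\Phi_1$ is then a move.

\subsection{Packing at the cost of walls.}
The next lemma is a version of Katok's basic lemma \cite{Ka} and of the transport of cubes in \cite{RS}.

\begin{lemma}\label{l:pack}
Let $W$ be a connected domain, $X\subset W$ a compact set and $O\subset\Int W$ an open set with $\vol(X)<\vol(O)$. There are a closed set $\Sigma$ of codimension $\geq1$, with $\partial W\subset\Sigma\subset W$, and a move $\Phi:M\priv\Sigma\to M$ such that $\Phi(X\priv\Sigma)\subset O$. On each compact set, $\Phi$ coincides with an element of $\Ham_c(\Int W)$.
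\end{lemma}
\prf Call {\it box} a product of $2n$ compact intervals, symplectically embedded in $W$. Cut a box by a regular grid into congruent open cells. Two adjacent cells and their common facet form a product $Q\times Q'$, where $Q$ is an open rectangle in a plane of conjugate coordinates. Two disjoint closed rectangles in $Q$ that are translates of each other can be exchanged by an element of $\Ham_c(Q)$ that acts on them by translations. Cutting off its Hamiltonian in $Q'$, we see that the transposition of the two cells is a move on the complement of the grid. Hence so is any permutation of the cells by translations, extended by the identity outside the box.

Choose an open set $O'\subset O$ with $\vol(O')>\vol(X)$, and put $X':=X\priv O'$. Then $\vol(X')<\vol(O'\priv X)$, so there is a compact set $S\subset O'\priv X$ with $\vol(\Int S)>\vol(X')$. Given $x\in X'$ and $y\in S$, some box contains neighbourhoods in $W$ of both points. Indeed, take a small box around $x$, with one facet on $\partial W$ if $x\in\partial W$, and bring $y$ inside it by an element of $\Ham_c(\Int W\priv\{x\})$. By compactness there is $\varrho>0$ such that any two subsets of $X'$ and $S$ of diameter $<\varrho$ lie in a common box.

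Cut $\Int S$ into small open pieces and $X'$ into much smaller compact ones. After subdividing the former, we get compact sets $A_1,\dots,A_l\subset X'$ that cover $X'$ and disjoint open sets $O_1,\dots,O_l\subset S$, all of diameter $<\varrho$, with $\vol(A_i)<\vol(O_i)$. In a box containing $A_i\cup O_i$, take a grid so fine that the cells meeting $A_i$ avoid $S$ and are fewer than the cells contained in $O_i$. Let $\Phi_i$ exchange each cell of the first kind with one of the second kind.

Put $\Phi:=\Phi_l\circ\dots\circ\Phi_1$, and let $\Sigma$ consist of $\partial W$ and of the points where this composition is undefined. A point of $X\priv\Sigma$ that is never moved lies in no $A_i$, hence lies in $O'$. Any other point of $X\priv\Sigma$ is sent to some $O_i$ the first time it moves, and stays there. \cqfd

\subsection{Graphs.}
This is a form of the $h$-principle for curves \cite{Gr}; a quantitative version appears in \cite{BHS}.

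\begin{lemma}\label{l:graph}
Let $G$ be a graph, and let $O$ and $W\subset W'$ be open sets with $G\priv O\subset W$. Assume that each component of $W$ meets $O$, and that each path in $W$ with endpoints in $O$ can be deformed into $O$, within $W'$ and with fixed endpoints. Then some $\varphi\in\Ham_c(W')$ maps $G$ into $O$.
\end{lemma}
\prf After applying an element of $\Ham_c(W)$, all the vertices lie in $O$. Then $G\priv O$ is covered by finitely many disjoint compact subarcs of the edges, contained in $W$ and with endpoints in $O$. We move them one at a time. Let $c_0$ be one of them. Since $2n\geq4$, general position turns the given deformation into an isotopy of embedded arcs $c_s\subset W'$, with $c_1\subset O$, which is stationary near the endpoints and meets the rest of the graph only there. We may assume that $c_s=c_0$ for $s\leq1/2$. Let $a(s)$ be the symplectic area swept up to time $s$.

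Near a point of the stationary part, take a small Darboux chart in $O\cap W'$ which avoids the moving part and the rest of the graph, and in which the arc is the $x_1$-axis. There we replace the arc by
$$
z_2=r_+(s)\beta_+(x_1)e^{iNx_1}+r_-(s)\beta_-(x_1)e^{-iNx_1},
$$
the other coordinates being zero. Here $\beta_\pm$ are disjoint bump functions with the same $L^2$-norm. This changes the swept area by $CN(r_+^2-r_-^2)$, for a constant $C\neq0$. Let $r_+=r_-$ grow from $0$ during $[0,1/2]$, and then vary $r_+$ so as to cancel $a(s)$. For $N$ large this can be done with small amplitudes.

The new isotopy sweeps zero area at all times. So the $1$-form $\om(\partial_sc_s,\cdot)$ has a primitive along $c_s$ that vanishes near both ends. Extend this primitive with the prescribed first derivatives, and cut it off near the moving part. The resulting Hamiltonian generates the isotopy and fixes the rest of the graph. \cqfd

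\subsection{Walls and the fundamental group.}
Put $e:=\max\{d(M),1\}$. The construction of the sets $F_j$ below is a variant of the Kolmogorov--Ostrand covers used by Dranishnikov \cite{Dr}.

\begin{lemma}\label{l:walls}
Let $\D\subset M$ be a smoothly embedded closed ball. There is a closed $\pi_1$-trivial submanifold $Y\subset M\priv\D$ of positive codimension, possibly empty, such that $M\priv Y$ is connected and the following holds. Let $U\subset M\priv\D$ be a closed tubular neighbourhood of $Y$, put $T_1:=M\priv\Int U$, and let $k\geq2$. Then there are domains $T_2,\dots,T_k\subset M\priv\D$ such that:
\begin{itemize}
\item $M\priv\Int T_j$ is $\pi_1$-trivial for $j\geq2$,
\item no point lies in more than $e$ of the sets $T_1,\dots,T_k$.
\end{itemize}
\end{lemma}
\prf We first find $Y$ such that $M\priv Y$ is connected and is a union of $e$ open $\pi_1$-trivial sets $V_1,\dots,V_e$. If $d:=d(M)$ is zero, take $Y=\emptyset$. Otherwise, a partition of unity subordinate to a cover by $d+1$ open $\pi_1$-trivial sets gives a map from $M$ to the simplex $\Delta^d$. Let $Y$ be the preimage of an interior regular value. It lies in each set of the cover, so it is $\pi_1$-trivial.

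Radial projection from this value gives a map $M\priv Y\to\partial\Delta^d$. For $1\leq i\leq d$, consider the open stars, in the barycentric subdivision of $\partial\Delta^d$, of the barycentres of the faces of dimension $i-1$. They are pairwise disjoint, and the preimage of each lies in one set of the cover. So the preimage $V_i$ of their union is $\pi_1$-trivial, and the $V_i$ cover $M\priv Y$.

If $d\geq2$, then $M\priv Y$ is connected. If $d=1$ and it is not, delete from $Y$ a component adjacent to two different components of $M\priv Y$. By van Kampen's theorem $M\priv Y$ remains $\pi_1$-trivial, and we repeat until it is connected. Finally, we apply a diffeomorphism of $M$ taking a small ball in $V_1$ onto $\D$. Then $\D\subset V_1$.

Given $U$, let $h_0,\dots,h_e$ be a partition of unity subordinate to $\Int U,V_1,\dots,V_e$, with $h_1=1$ on $\D$. Choose distinct primes $a_{ji}$, for $2\leq j\leq k$ and $0\leq i\leq e$. Let $F_j$ be the closed set where $\max_ia_{ji}h_i$ is attained by at least two indices. It avoids $\D$. Its complement is a disjoint union of open sets, on each of which some $h_i$ is positive, so this complement is $\pi_1$-trivial.

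Fix $x\in M$. For each $j$ with $x\in F_j$, draw an edge between two indices $i\neq i'$ such that $a_{ji}h_i(x)=a_{ji'}h_{i'}(x)>0$. A cycle in this graph would give a multiplicative relation between distinct primes. So there are fewer edges than indices with $h_i(x)>0$. Thus $x$ lies in at most $e$ of the $F_j$, and in at most $e-1$ of them if $x\in T_1$. Any $e+1$ of the compact sets $T_1,F_2,\dots,F_k$ therefore have empty intersection. We take for $T_j$ a small enough neighbourhood of $F_j$. \cqfd

\section{Emptying a face.}\label{s:face}
In this section and the next, a pair of balls $(B,B_0)$ is fixed.

\begin{definition}
Let $X\supset B_0$ be compact and $O$ open. We write $X\into O$ if there are an open set $K\supset X$, a set $\Gamma$ of codimension $\geq2$ that is closed in $K$ and disjoint from $B_0$, and a move $K\priv\Gamma\to O$ that is the identity near $B_0$. We call $\Gamma$ the {\em barrier}. For a compact set $X'\supset B_0$, we write $X\prec X'$ if $X\into O$ for every open set $O\supset X'$.
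\end{definition}

If $X\prec X'$ and $X'\into O$, then $X\into O$. Indeed, let $(K',\Gamma',\Phi')$ realize $X'\into O$, and let $(K,\Gamma,\Phi)$ realize $X\into K'$. Then $\Phi'\circ\Phi$ is a move with barrier $\Gamma\cup\Phi^{-1}(\Gamma')$. In particular, $\prec$ is transitive.

A {\it face} is a product of points and compact intervals in a Darboux chart.

\begin{proposition}\label{p:face}
Let $\sigma$ be a face with $2\leq\dim\sigma\leq2n-1$, and let $A\supset B_0$ be a compact set disjoint from $\sigma\priv\partial\sigma$. Then $A\cup\sigma\prec A\cup\partial\sigma$.
\end{proposition}

The proof occupies the rest of the section.

\subsection{Reduction to a local model.}
In each plane of conjugate coordinates, the factor of $\sigma$ is a rectangle, a segment or a point. Let $m$ be the number of segments. We group the coordinates so that
$$
\sigma=\{x\in P,\ y=0,\ w\in C,\ w'=0\},
$$
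in the following way.
\begin{itemize}
\item If $m\geq1$, then $(x,y)\in T^*\R^m$ gathers the planes of the segments, and we rescale so that $P=[-1,1]^m$.
\item If $m=0$, there is at least one rectangle and at least one point. Then $x=z_2\in\C$ is the plane of one rectangle $P$, and $y=z_1\in\C$ is the plane of one point.
\item In both cases $w$ gathers the remaining rectangles, whose product is $C$, and $w'$ gathers the remaining points.
\end{itemize}

Let $O\supset A\cup\partial\sigma$ be open. Choose boxes $C_0\Subset C_1\Subset C$ and compact sets $P_0\Subset P_1\Subset P$, each contained in the interior of the next, such that $\sigma\priv\Int(P_0\times C_0)\subset O$. The $P_i$ are concentric cubes if $m\geq1$, and will be discs if $m=0$. For $r$ small, the set
$$
R:=\{(x,w)\in P_1\times C_1,\ |y|\leq r,\ |w'|\leq r\}
$$
avoids $A$, and its points with $(x,w)\notin P_0\times C_0$ lie in $O$. For $\eta<r$, put $R_\eta:=R\cap\{|y|<\eta,\ |w'|<\eta\}$. Then $K:=(O\priv R)\cup R_\eta$ is an open neighbourhood of $A\cup\sigma$. Extending by the identity on $O\priv R$, it is enough to prove the following.

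\medskip
\noindent{\bf Claim.} {\it For some $\eta>0$, there are a closed set $\Gamma\subset R_\eta$ of codimension $\geq2$ and a Hamiltonian isotopy of embeddings of $R_\eta\priv\Gamma$ into $R$ with the following properties. Its Hamiltonian vanishes near $\partial(P_1\times C_1)$, and at the end no point has $(x,w)\in P_0\times C_0$.}
\medskip

None of our Hamiltonians depends on $w'$, which we omit from now on. Fix a function $\beta(w)\in[0,1]$, equal to $1$ on $C_0$ and supported in $\Int C_1$; if there is no variable $w$, put $\beta=1$. The flow of a Hamiltonian $\beta(w)H(x,y)$ preserves $\beta$, and acts on $(x,y)$ as the flow of $H$ run at speed $\beta$. Under such a flow, a point with $\beta<1$ never has $w\in C_0$.

\subsection{The case $m\geq2$.}
Take $\Gamma:=\{x=0\}$. Let $\zeta(x)\in[0,1]$ be equal to $1$ on $P_0$ and supported in $\Int P_1$. Put $\xi(x):=\sqrt m\,\zeta(x)\,x/|x|$, and consider the flow of $\beta(w)\langle y,\xi(x)\rangle$. Along it $|x|$ does not decrease, so it is defined on $R_\eta\priv\Gamma$ for positive times. The matrix $D\xi$ is symmetric and non-negative on $P_0\priv\{0\}$, and bounded elsewhere. Hence
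$$
\tfrac d{dt}|y|^2=-2\beta\langle y,D\xi\,y\rangle\leq c|y|^2
$$
for a constant $c$. For $\eta$ small the trajectories therefore stay in $R$ up to time $1$. By then, every point with $\beta=1$ has left $\{x\in P_0\}$.

\subsection{The case $m=1$.}
Here $x$ and $y$ are real, and $C$ has dimension at least $2$. The face is ruled by the characteristics in the direction $x$. We split its middle part into thin tubes, lift these to different heights $y$, and route them around $C_0$. The lifting is in the spirit of symplectic folding \cite{LM}.

Write $P_0=[-b_0,b_0]$ and $P_1=[-b_3,b_3]$, and choose $b_0<b_1<b_2<b_3$. Fix three functions of $x$:
\begin{itemize}
\item $\zeta\in[0,1]$, equal to $1$ on $[-b_2,b_2]$ and supported in $(-b_3,b_3)$,
\item $\chi$, with $\chi'=1$ on $[-b_1,b_1]$ and supported in $(-b_2,b_2)$,
\item $\theta\in[0,1]$, equal to $1$ on $[-b_0,b_0]$ and supported in $(-b_1,b_1)$.
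\end{itemize}
Pick $w_*\in\Int C_1\priv C_0$, then $\kappa\in(0,1)$ with $2\kappa\operatorname{diam}C_1<\operatorname{dist}(w_*,C_0)$, and an integer $L>1/\kappa$. Put $L':=L^{\dim C}$, and choose $h>0$ with $hL'\max|\chi'|<r/2$. We will then take $\delta$ and $\eta$ small.

In the $w$-space, consider the grid of mesh $\delta$. Let $Q_\alpha$ be those of its open cubes whose closures meet $C_0$, and let $w_\alpha$ be their centres. Label each cube by $\ell_\alpha\in\{1,\dots,L'\}$, according to its position in the grid modulo $L$. Put $d_\alpha:=(1-\kappa)(w_*-w_\alpha)$. The centres of two cubes with the same label differ by at least $L\delta$ in some coordinate, and $\kappa L>1$. So for $\delta$ small and each $s\in[0,1]$:
\begin{equation}\label{e:cubes}
\begin{array}{l}
\text{the cubes $Q_\alpha+sd_\alpha$ lie in $\Int C_1$, those with the same label}\\
\text{are pairwise disjoint, and for $s=1$ they all avoid $C_0$.}
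\end{array}
\end{equation}

\noindent\underline{Step 1:} {\it splitting.} Let $\tau(w)\in[0,1]$ be a smooth function that vanishes exactly on $\bigcup\partial Q_\alpha$ and equals $1$ outside a compact subset of $\Int C_1$. The barrier is
$$
\Gamma:=\{x=0,\ \tau(w)=0\}.
$$
On its complement, consider the Hamiltonian
$$
y\,V(x,\tau(w)),\qquad V(x,\tau):=(1-\tau)\,\zeta(x)\,\frac x{\sqrt{x^2+\tau^2}}.
$$
Its flow preserves $\tau$, and satisfies $\dot x=V$ and $\dot y=-y\,\partial_xV$. So $|x|$ does not decrease, and no trajectory approaches $\Gamma$. Since $\partial_xV\geq-\max|\zeta'|$, we have $|y|<\eta':=\eta\exp(\max|\zeta'|)$ up to time $1$.

At time $1$, all the points with $\tau=0$ have $|x|>b_2$. Over $\{|x|\leq b_2\}$, the image of $R_\eta\priv\Gamma$ is therefore the disjoint union of the {\it tubes} $\{w\in Q_\alpha\}$ and of an {\it outer part} $\{w\notin\bigcup\overline{Q}_\alpha\}$, each of which is relatively open. A Hamiltonian supported in $\{|x|<b_2\}$ can thus be chosen independently on each of these pieces. On the outer part we will always take it to be zero.

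\smallskip
\noindent\underline{Step 2:} {\it lifting.} On the tube $\alpha$, apply the flow of $-\ell_\alpha h\chi(x)$. It fixes $(x,w)$ and adds $t\ell_\alpha h\chi'(x)$ to $y$, so we get an isotopy of embeddings. At time $1$, the part of the tube $\alpha$ over $\{|x|\leq b_1\}$ satisfies $|y-\ell_\alpha h|<\eta'$.

\smallskip
\noindent\underline{Step 3:} {\it rerouting.} Let $f_\alpha$ be the linear function of $w$ whose Hamiltonian vector field is the constant vector $d_\alpha$. On the tube $\alpha$, apply the flow of $\theta(x)f_\alpha(w-w_\alpha)$. It is given by
$$
(x,y,w)\longmapsto\big(x,\ y-t\theta'(x)f_\alpha(w-w_\alpha),\ w+t\theta(x)d_\alpha\big).
$$
Only the points with $|x|<b_1$ move. Their coordinate $y$ changes by at most $c\delta$, where $c$ depends only on $\theta$ and $C_1$. Choose $\delta$ and $\eta$ so that $c\delta+\eta'<\min\{h,r\}/2$. Then tubes with different labels stay at different heights, and above the outer part. Tubes with the same label stay disjoint by \eqref{e:cubes}. We therefore have an isotopy of embeddings into $R$.

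At the end, consider a point with $|x|\leq b_0$. If it belongs to a tube, then $w\notin C_0$ by \eqref{e:cubes}. If it belongs to the outer part, then $w\notin C_0$ because the $\overline Q_\alpha$ cover $C_0$.

\subsection{The case $m=0$.}
Identify the interior of $P$ symplectically with a round disc, and take $P_i:=\{|z_2|^2\leq2a_i\}$, with $0<a_0<a_1$. We first open the disc $\{z_1=0\}$ into an annulus. We then push this annulus outwards, and pay for the area by winding in the direction $z_1$. The second step is an explicit instance of the flexibility of open symplectic submanifolds of codimension two \cite{Gr}.

Define $q,p\in\C$ by $z_2=(q-ip)/\sqrt2$ and $\bar z_1=(q+ip)/\sqrt2$. These are Darboux coordinates, with $\om=\operatorname{Re}(dp\wedge d\bar q)$. The barrier is $\Gamma:=\{q=0\}$. On its complement, write $q=\rho e^{i\vartheta}$ and $p=(s+i\mu/\rho)e^{i\vartheta}$. Then
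$$
\om=ds\wedge d\rho+d\mu\wedge d\vartheta,\qquad 2|z_1|^2=(\rho-\mu/\rho)^2+s^2,\qquad |z_2|^2=2\mu+|z_1|^2 .
$$
Put $\mu_+:=\max\{\mu,0\}$. On $R_\eta\priv\Gamma$, these formulas give
\begin{equation}\label{e:thin}
|s|,\ |\rho-\mu/\rho|,\ |\rho-\sqrt{\mu_+}|<\sqrt2\,\eta,\qquad -\eta^2/2<\mu\leq a_1 .
\end{equation}
Fix $\eps>0$ with $4\eps<r$ and $10\eps^2<a_0$. Let $g(\mu)>0$ be a smooth function equal to $\sqrt\mu$ for $\mu\geq\eps^2/2$, with $\sqrt{\mu_+}\leq g\leq\eps$ for $\mu\leq\eps^2/2$. Consider the compact annulus
$$
\mathcal A:=\{s=0,\ \rho=g(\mu),\ 0\leq\mu\leq a_1\}.
$$
On $\mathcal A$ we have $|z_1|\leq\eps$, and $z_1=0$ where $\mu\geq\eps^2/2$.

\smallskip
\noindent\underline{Step 1:} {\it opening the disc.} Let $f(\mu)\in[0,\eps]$ be a smooth function that vanishes for $\mu\geq\eps^2$ and is uniformly $\eta$-close to $g-\sqrt{\mu_+}$. The flow of $H_1:=f(\mu)s$ preserves $s$ and $\mu$, and takes $\rho$ to $\rho_t=\rho+tf(\mu)$. So it is defined off $\Gamma$ for positive times. By \eqref{e:thin}, for $t\in[0,1]$,
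$$
\Big|\rho_t-\frac\mu{\rho_t}\Big|\leq\Big|\rho-\frac\mu\rho\Big|+tf+\frac{|\mu|}\rho\,\frac{tf}{\rho_t}\leq2\eps+2\sqrt2\,\eta .
$$
For $\eta$ small, the points that move therefore stay in $\{|z_1|<r\}\times\Int P_1$. At time $1$ they satisfy $|\rho-g(\mu)|<3\eta$, as do the points that do not move. Hence the image lies in any prescribed neighbourhood of $\mathcal A$, provided $\eta$ is small enough.

\smallskip
\noindent\underline{Step 2:} {\it pushing the annulus.} Put $\zeta:=s+i(\rho-g(\mu))$ and $\vartheta':=\vartheta-g'(\mu)s$. For an integer $N$, put
$$
\xi:=\zeta e^{iN\vartheta'},\qquad\nu:=\mu-N|\zeta|^2/2 .
$$
Both $(\zeta,\mu,\vartheta')$ and $(\xi,\nu,\vartheta')$ are symplectic coordinates off $\Gamma$, and $\mathcal A=\{\xi=0,\ 0\leq\nu\leq a_1\}$. Fix $c\in(a_0,a_1)$ and a smooth function $h(\nu)$ that vanishes near $[c,\infty)$ and satisfies $a_0<\nu+h(\nu)^2\leq c$ on $[0,c]$. Consider the flow of $\sqrt{2/N}\,h(\nu)\operatorname{Re}\xi$. A trajectory that starts on $\mathcal A$ keeps $\nu$ and $\vartheta'$ constant, and satisfies
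$$
|\zeta|=t\sqrt{2/N}\,|h(\nu)|,\qquad\mu=\nu+t^2h(\nu)^2 .
$$
For $N$ large, the points of $\mathcal A$ that move thus stay very close to $\mathcal A\cap\{\mu\leq c\}$, which is a compact subset of $\{|z_1|<r\}\times\Int P_1$. At time $1$, all the points of $\mathcal A$ have $\mu>a_0$. Cutting off, we get a smooth function $H_2$, with compact support in $\{|z_1|<r\}\times\Int P_1$, whose time-one map takes $\mathcal A$ into $\{z_2\notin P_0\}$. The same holds for a neighbourhood of $\mathcal A$.

Note that $H_2$ does not depend on $\eta$. Choose $\eta$ so that step 1 ends in this neighbourhood, and apply the flow of $\beta H_1$ followed by that of $\beta H_2$. All the points stay in $R$, and those with $\beta=1$ end in $\{z_2\notin P_0\}$. This completes the proof of the claim and of proposition \ref{p:face}. \cqfd

\section{Barriers for thin sets.}\label{s:thin}
\begin{proposition}\label{p:thin}
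Let $X\subset M$ be a compact set of codimension $\geq1$ such that $X\cup\overline B$ is $\pi_1$-trivial. Then $B_0\cup X\into B$.
\end{proposition}
\prf Choose a $\pi_1$-trivial domain $V$ with $X\cup\overline B\subset\Int V$. Joining two different components by a thin tube preserves $\pi_1$-triviality, so we may assume that $V$ is connected.

Call a compact set $L\supset B_0$ {\it good} if $L\into B$. Every small enough compact neighbourhood of a good set is good. Call a domain $N$ {\it absorbing} if $B_0\subset\Int N$, $N\subset\Int V$, and every path in $V\priv\Int N$ with endpoints on $\partial N$ can be deformed into $\partial N$, within $V\priv\Int N$ and with fixed endpoints.

Absorbing domains arise as follows. Let $V'$ be the domain obtained from $V$ by removing a thin collar of $\partial V$. Let $L\supset B_0$ be a subcomplex of a smooth triangulation of $V'$ that contains the whole $1$-skeleton. Then $V$ is obtained from a smooth regular neighbourhood of $L$ by attaching a handle for each simplex not in $L$, and a collar. These handles have index at least $2$. Hence $L$ has arbitrarily small absorbing neighbourhoods.

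\smallskip
\noindent\underline{Step 1:} {\it there is a good absorbing domain.} Triangulate $V'$ with $B_0$ as a subcomplex, and let $G$ be the $1$-skeleton. Let $B_1\subset B$ be a concentric closed ball slightly larger than $B_0$. We apply lemma \ref{l:graph} with
$$
O=B,\qquad W=\Int V\priv B_1,\qquad W'=M\priv B_1 .
$$
The set $W$ is connected. A path in $W$ with endpoints in $B$ can be closed up in $B\priv B_1$. The resulting loop lies in $V$, so it is contractible in $M$, and hence in $W'$. We get a Hamiltonian diffeomorphism that fixes $B_1$ and maps $G$ into $B$. So $B_0\cup G$ is good, and so are its small absorbing neighbourhoods.

\smallskip
\noindent\underline{Step 2:} {\it if $N$ is a good absorbing domain and $Z\subset\Int V$ is a face of dimension $2n-1$, then $N\cup Z$ lies in the interior of a good absorbing domain.} Enlarging $N$ slightly along a collar keeps it good and absorbing. By Sard's theorem we may therefore assume that $\partial N$ is transverse to $Z$ and to all its boundary faces. Take $V'$ with $N\cup Z\subset\Int V'$, and triangulate it smoothly with $N$ and $Z$ as subcomplexes. Let $G_1$ be the union of the edges that are not contained in $Z$, so that $G_1\cap Z$ is finite. The complex $L:=N\cup Z\cup G_1$ contains the $1$-skeleton. It is therefore enough to show that $L$ is good.

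Let $N^+$ be a further small enlargement of $N$, still good and absorbing. Cut $Z$ by coordinate hyperplanes into a grid whose vertices include the points of $G_1\cap Z$. Take the grid so fine that each of its faces that meets $N$ lies in $N^+$.

We now remove the faces of dimension $\geq2$ that are not contained in $N^+$, one at a time and in order of decreasing dimension. When the turn of a face $\sigma$ comes, all the larger faces containing it have been removed. So $\sigma\priv\partial\sigma$ is disjoint from $N$, from $G_1$ and from the other remaining faces, and proposition \ref{p:face} applies. We obtain
$$
L\prec N^+\cup G,
$$
where the graph $G$ is the union of $G_1$ and the $1$-skeleton of the grid.

Let $(K,\Gamma,\Phi)$ realize $N^+\into B$, and let $O\subset K$ be the union of $N^+$ and a thin open collar. Since $N^+$ is absorbing, lemma \ref{l:graph} applies with $W=W'=\Int V\priv N^+$. It gives a Hamiltonian diffeomorphism that is the identity on $N^+$ and maps $N^+\cup G$ into $K$. Hence $N^+\cup G$ is good, and so is $L$.

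\smallskip
\noindent\underline{Step 3:} {\it conclusion.} Every hypersurface is locally a coordinate hyperplane in a Darboux chart. So $X$ is covered by countably many faces $Z_1,Z_2,\ldots\subset\Int V$ of dimension $2n-1$. The first two steps give good absorbing domains $N_0,N_1,\dots$ with $N_{i-1}\cup Z_i\subset\Int N_i$. By compactness, $X$ lies in one of them. \cqfd

\section{Proof of theorem \ref{t:main}.}\label{s:proof}
Since $O$ is connected, we can almost fill it with finitely many small disjoint balls and join them by thin tubes. This gives a pair of balls $(B,B_0)$ with $\overline B\subset O$ and $k\vol(B_0)>\vol(M)$. In the same way we find a smoothly embedded closed ball $\D$ with $\overline B\subset\Int\D$ and $\vol(M\priv\D)<\vol(B_0)$.

We will cover $M$ by $k$ open sets, each of which is sent by a move into a Hamiltonian image of $B$. This proves the theorem: the cover can be shrunk to a cover by compact sets, and on each of these the move is a Hamiltonian diffeomorphism. Recall that $e=\max\{d(M),1\}$. The second assumption on $k$ says precisely that
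\begin{equation}\label{e:count}
2k-e\geq2n+1 .
\end{equation}

\noindent\underline{Step 1:} {\it placing $k-1$ balls.} Let $X\subset\D$ be compact with $\vol(X)<\vol(B_0)$. By lemma \ref{l:pack} with $W=\D$, there are elements of $\Ham_c(\Int\D)$ that map $\Int B_0$ over all of $X$ except an arbitrarily small volume. We apply this $k-1$ times, each time to as large a part as possible of what is still uncovered in $\D$. We get images $(B^j,B_0^j)$ of $(B,B_0)$ in $\Int\D$, for $2\leq j\leq k$. The volume that the $B_0^j$ leave uncovered in $M$ exceeds
$$
\max\big\{\vol(M)-(k-1)\vol(B_0),\ \vol(M\priv\D)\big\}<\vol(B_0)
$$
by as little as we wish. So there is a compact set $E$ such that
\begin{equation}\label{e:E}
\vol(E)<\vol(B_0),\qquad M=\Int E\cup\Int B_0^2\cup\dots\cup\Int B_0^k .
\end{equation}

\noindent\underline{Step 2:} {\it the first open set.} Let $Y$ be given by lemma \ref{l:walls}. It is $\pi_1$-trivial and disjoint from $\overline B$, so proposition \ref{p:thin} provides a neighbourhood $K$ of $B_0\cup Y$, a barrier $\Gamma$ and a move $\Psi:K\priv\Gamma\to B$. Choose a closed tubular neighbourhood $U\subset K\priv\D$ of $Y$, and let $T_1,\dots,T_k$ be as in lemma \ref{l:walls}.

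The domain $T_1=M\priv\Int U$ is connected and contains $B_0$ in its interior. Lemma \ref{l:pack} gives walls $\Sigma\subset T_1$ and a move $\Phi$ that is the identity on $\Int U$ and sends $(E\cap T_1)\priv\Sigma$ into $B_0$. Put
$$
\Gamma_1:=\Sigma\cup(\Gamma\cap U),\qquad\Omega_1:=\Int E\priv\Gamma_1 .
$$
Then $\Psi\circ\Phi$ is a move from $\Omega_1$ to $B$. The set $\Gamma_1$ is compact and has codimension $\geq1$, and $\Gamma_1\priv T_1$ has codimension $\geq2$.

\smallskip
\noindent\underline{Step 3:} {\it the other open sets.} Fix $j\geq2$. Let $X_j$ consist of $\Gamma_1\priv\Int T_j$ together with one interior point of each component of $T_j$. Since $M\priv\Int T_j$ is $\pi_1$-trivial and contains $\D$, the set $X_j\cup\overline{B^j}$ is $\pi_1$-trivial. Proposition \ref{p:thin}, for the pair $(B^j,B_0^j)$, provides a neighbourhood $K'$ of $B_0^j\cup X_j$, a barrier $\Gamma'$ and a move $\Psi':K'\priv\Gamma'\to B^j$.

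The set $\Gamma_1$ has measure zero, and $K'$ meets the interior of each component $W$ of $T_j$. So $B_0^j\cup\Gamma_1$ has an open neighbourhood $K_j$ such that $K_j\priv\Int T_j\subset K'$ and
$$
\vol(\overline{K_j}\cap W)<\vol(K'\cap\Int W)\qquad\text{for every }W.
$$
Applying lemma \ref{l:pack} in each $W$, we get walls $\Sigma'\subset T_j$ and a move $\Phi'$ that is the identity outside $T_j$ and sends $K_j\priv\Sigma'$ into $K'$. Put
$$
\Gamma_j:=K_j\cap\big(\Sigma'\cup\Phi'^{-1}(\Gamma')\big),\qquad\Omega_j:=K_j\priv\Gamma_j .
$$
Then $\Omega_j$ is open and contains $B_0^j$, and $\Psi'\circ\Phi'$ is a move from $\Omega_j$ to $B^j$. Again $\Gamma_j$ has codimension $\geq1$, and $\Gamma_j\priv T_j$ has codimension $\geq2$.

\smallskip
\noindent\underline{Step 4:} {\it general position.} Composing finitely many Hamiltonian flows, we get a smooth family $g_a$ of Hamiltonian diffeomorphisms, with $a$ in a small ball of some $\R^N$ and $g_0=\mathrm{id}$, such that $a\mapsto g_a^{-1}(x)$ is a submersion for every $x\in M$. Put $a_1:=0$. For small enough $a_2,\dots,a_k$, compactness gives the following:
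\begin{itemize}
\item the sets $\Int E$ and $g_{a_j}(B_0^j)$, $j\geq2$, still cover $M$, by \eqref{e:E},
\item $\Gamma_1\subset g_{a_j}(K_j)$ for all $j\geq2$,
\item no point lies in more than $e$ of the sets $g_{a_j}(T_j)$, $j\geq1$.
\end{itemize}
Split each $\Gamma_j$ into $\Gamma_j\cap T_j$ and $\Gamma_j\priv T_j$. This splits $\bigcap_{j=1}^kg_{a_j}(\Gamma_j)$ into $2^k$ intersections. Those with more than $e$ factors of the first kind are empty by the third property. In each of the others, the codimensions of the factors add up to at least $2k-e$, which exceeds $2n$ by \eqref{e:count}. Each factor lies in countably many submanifolds, so by Sard's theorem these intersections are also empty for almost every $(a_2,\dots,a_k)$. Fix such parameters.

The sets $g_{a_j}(\Omega_j)$, $1\leq j\leq k$, cover $M$. Indeed, a point outside $\Gamma_1$ lies in $\Omega_1$ or in some $g_{a_j}(B_0^j)$. A point of $\Gamma_1$ lies in every $g_{a_j}(K_j)$ with $j\geq2$, and avoids at least one of the barriers $g_{a_j}(\Gamma_j)$. Each of these $k$ open sets is sent by a move into a Hamiltonian image of $B\subset O$, as required. \cqfd

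\end{document}
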